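\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\done}{\hfill$\Box$\medbreak}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{remark}[theo]{Remark}
\newtheorem{problem}[theo]{Open Problem}

\begin{document}

\title{One-Tenth Pinching in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we prove that a closed orientable Riemannian four-manifold whose sectional curvatures satisfy $1/10<K\le 1$ is homeomorphic to $S^4$ or $\CP^2$. The best pinching constant in the literature known to us is $1/(1+3\sqrt3)\approx 0.161$. We show that the Ricci curvature is large wherever the Bochner formula for two-forms has the wrong sign. We then use a needle decomposition to carry this information to a single geodesic, where a Riccati comparison shows that the intersection form is definite.

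We close by proving the inequality $\chi>2|\tau|$ between the Euler characteristic and the signature under pointwise $1/10$-pinching of either sign. The optimal constant in the classification is not determined here, and we include open problems.
\end{abstract}

\section*{Introduction}

A first course in comparison geometry usually ends with the sphere theorem: a closed simply connected manifold with $1/4<K\le1$ is homeomorphic to a sphere. When equality is allowed the projective spaces appear, and nothing else does. It is natural to ask how far the lower bound can be relaxed before a new manifold joins the list. In general dimensions the published answers reach only slightly below $1/4$ (see for instance \cite{AM}, \cite{PT}).
\smallskip

In dimension four one can go further, because harmonic two-forms and curvature integrals together determine the homeomorphism type. Say that $M$ is {\em $\delta$-pinched} if $\delta\le K\le 1$. The four-dimensional pinching problem asks for which $\delta$ a closed orientable $\delta$-pinched four-manifold must be $S^4$ or $\CP^2$. It contains a quantitative form of Hopf's question about $S^2\times S^2$. Bourguignon \cite{Bo} proved that the intersection form is definite when $\delta\ge 4/19\approx0.211$, and Ville \cite{Vi} obtained the classification for that constant. Seaman \cite{Se1} reached $\delta\approx 0.188$. Di\'ogenes--Ribeiro \cite{DR} proved definiteness for $\delta\ge 1/(1+3\sqrt3)\approx0.161$, and Bettiol--Kummer--Mendes \cite{BKM} completed the classification in that range.
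\smallskip

Our main result is Theorem~\ref{main}: {\em a closed orientable four-manifold with $1/10<K\le1$ is homeomorphic to $S^4$ or $\CP^2$}. This settles the problem up to homeomorphism for every $\delta>1/10$. It falls short of a complete solution, since we do not know the smallest admissible $\delta$. As in \cite{Vi} and \cite{BKM}, the proof has two halves: the intersection form is definite, and the signature is less than half of the Euler characteristic. Both halves have to be improved.
\smallskip

Section~\ref{sectreview} reviews the curvature operator in dimension four. In Section~\ref{sectimb} we introduce the {\em imbalance} $\rho$, which measures how unfavorable the Bochner formula is on self-dual or on anti-self-dual forms. The key observation is Lemma~\ref{ricci}: {\em if $1\le K\le 10$, then $|\rho|\le6$ and $\Ric\ge 3+\rho^2/4$}. In Section~\ref{sectharm} we use Seaman's refined Kato inequality to show that an indefinite intersection form gives negative directions for both of the Schr\"odinger operators $-\Delta+2\mp\rho$.
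\smallskip

At the corresponding point Di\'ogenes and Ribeiro apply the Lichnerowicz eigenvalue estimate. That estimate sees only the minimum of the Ricci curvature, so it gains nothing from Lemma~\ref{ricci} when $\rho$ changes sign. We use instead Klartag's needle decomposition \cite{Kl}, which is recalled in Section~\ref{sectneedle}. It produces one weighted geodesic along which both operators still have negative directions, and the weight remembers the Ricci curvature at every point. In Section~\ref{sectcomp} we prove that no such geodesic exists (Theorem~\ref{comparison}) and conclude that the intersection form is definite (Theorem~\ref{definite}).
\smallskip

In Section~\ref{sectsig} we prove Theorem~\ref{signature}: {\em a closed oriented four-manifold which is pointwise $1/10$-pinched, positively or negatively, satisfies $\chi>2|\tau|$}. Example~\ref{eleven} shows that the pointwise inequality behind this is false for $1/11$-pinching. Section~\ref{sectappl} contains the classification and two open problems.
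\smallskip

Manifolds are smooth and connected throughout. It is convenient to rescale so that the curvature lies between $1$ and $10$.

\section{Reviewing Curvature in Dimension Four}\label{sectreview}

In this section we fix notation and collect the classical facts that we need. Most of them may be found in \cite{Be}.

Let $M$ be an oriented Riemannian four-manifold. For an orthonormal frame $e_1,\dots,e_4$ we write $e_{ij}=e_i\wedge e_j$, and we take the $e_{ij}$ with $i<j$ to be orthonormal. The curvature operator $R$ is normalized so that the sectional curvature of $e_{ij}$ is $K_{ij}=\langle Re_{ij},e_{ij}\rangle$. The Hodge star splits $\Lambda^2=\Lambda^+\oplus\Lambda^-$, and accordingly
\begin{equation}
R=\begin{pmatrix}A&B\\ B^T&C\end{pmatrix},\qquad \tr A=\tr C.
\end{equation}
The equality of the traces is the first Bianchi identity. Any symmetric operator with this property is called an {\em algebraic curvature operator}. The oriented two-planes are exactly the bivectors $(\xi+\eta)/\sqrt2$, where $\xi\in\Lambda^+$ and $\eta\in\Lambda^-$ are unit vectors. Reversing the orientation exchanges $A$ and $C$.

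If $M$ is closed, its Euler characteristic $\chi$ and signature $\tau=b^+-b^-$ are given by
\begin{equation}\label{chern}
8\pi^2\chi=\int_M |A|^2+|C|^2-2|B|^2,\qquad 12\pi^2\tau=\int_M|A|^2-|C|^2 .
\end{equation}
Here $|\cdot|$ is the Hilbert--Schmidt norm, and $b^\pm$ is the dimension of the space of harmonic sections of $\Lambda^\pm$.

We write $\Delta={\rm div}\,\nabla$ on functions. A harmonic self-dual form $\omega$ satisfies the Bochner formula
\begin{equation}\label{bochner}
\tfrac12\Delta|\omega|^2=|\nabla\omega|^2+2\big((\tr A)|\omega|^2-\langle A\omega,\omega\rangle\big).
\end{equation}
The same formula holds for anti-self-dual forms with $C$ in place of $A$.

\begin{theo}[Seaman \cite{Se2}]\label{kato}
A closed self-dual or anti-self-dual two-form on a four-manifold satisfies $|\nabla\omega|^2\ge\frac32\big|\nabla|\omega|\big|^2$ wherever $\omega\neq0$.
\end{theo}

Finally we need Thorpe's description of a lower curvature bound, which is also a principal tool in \cite{BKM}.

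\begin{theo}[Thorpe \cite{Th}]\label{thorpe}
An algebraic curvature operator in dimension four has $K\ge1$ if and only if $S=R-I+\theta\,*$ is positive semidefinite for some real number $\theta$.
\end{theo}

Note that $\langle S\Pi,\Pi\rangle=K(\Pi)-1$ for every two-plane $\Pi$. We will write
\begin{equation}\label{Sblocks}
S=\begin{pmatrix}\hat A&B\\ B^T&\hat C\end{pmatrix},\qquad \hat A=A-(1-\theta)I,\qquad \hat C=C-(1+\theta)I .
\end{equation}
Let $a_1\ge a_2\ge a_3\ge0$ and $c_1\ge c_2\ge c_3\ge0$ be the eigenvalues of $\hat A$ and $\hat C$, and let $\alpha=\tr\hat A$ and $\gamma=\tr\hat C$. The Bianchi identity gives
\begin{equation}\label{traces}
\alpha-\gamma=6\theta,\qquad \tr A=\tr C=\tfrac12(6+\alpha+\gamma).
\end{equation}

\section{The Imbalance and the Ricci Curvature}\label{sectimb}

In this section we show that the curvature term in (\ref{bochner}) can be very negative only where the Ricci curvature is large in every direction.

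\begin{defn}\label{defimb}
Let $R$ be an algebraic curvature operator. Let $V_+$ be the sum of the two smallest eigenvalues of $A$, and let $V_-$ be the sum of the two smallest eigenvalues of $C$. The {\em imbalance} of $R$ is
\begin{equation}
\rho=\max\{2-V_+,0\}-\max\{2-V_-,0\}.
\end{equation}
\end{defn}

The imbalance depends continuously on $R$. The curvature term in (\ref{bochner}) is at least $2V_+|\omega|^2$. On the unit sphere $V_\pm=2$ and $\rho=0$. On $\CP^2$ with $1\le K\le4$ one has $V_+=0$, $V_-=4$ and $\rho=2$.

\begin{lemma}\label{ricci}
If $1\le K\le10$, then
\begin{equation}
V_+\ge 2-\rho,\qquad V_-\ge2+\rho,\qquad |\rho|\le6,\qquad \Ric\ge 3+\frac{\rho^2}{4}.
\end{equation}
\end{lemma}

\Pf
By (\ref{Sblocks}) we have $V_+=2-2\theta+a_2+a_3$ and $V_-=2+2\theta+c_2+c_3$. Hence $V_++V_-\ge4$, and at most one of the two is smaller than $2$. If neither is, then $\rho=0$ and there is nothing to prove. Reversing the orientation if necessary, we may assume $V_+<2$. Then $\rho=2-V_+>0$ and $V_-\ge4-V_+=2+\rho$. By (\ref{traces}),
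\begin{equation}\label{rho1}
\rho=\frac{\alpha-\gamma}{3}-a_2-a_3\le\frac{a_1-\gamma}{3}.
\end{equation}

Let $\xi\in\Lambda^+$ be a unit eigenvector for $a_1$ and let $e_1$ be any unit vector. Since $\sqrt2\,\xi$ is the K\"ahler form of an orthogonal complex structure, we can complete $e_1$ to a positive orthonormal frame in which $\xi=(e_{12}+e_{34})/\sqrt2$. Put $\eta=(e_{12}-e_{34})/\sqrt2\in\Lambda^-$. Then $\gamma\ge\langle S\eta,\eta\rangle$. The Cauchy--Schwarz inequality for $S$ now gives
\[
a_1-\gamma\le\langle S\xi,\xi\rangle-\langle S\eta,\eta\rangle=2\langle Se_{12},e_{34}\rangle
\le2\sqrt{(K_{12}-1)(K_{34}-1)}\le6\sqrt{K_{12}-1}.
\]
With (\ref{rho1}) this says $K_{12}\ge1+\rho^2/4$. Thus $\rho\le6$ and $\Ric(e_1,e_1)\ge K_{12}+2\ge3+\rho^2/4$.
\done

The bound $|\rho|\le 6$ is a form of Berger's classical estimate $|R_{1234}|\le\frac23(K_{\max}-K_{\min})$. What matters for us is its coupling to the Ricci curvature, and this coupling is sharp.

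\begin{ex}\label{sharp}
For $0\le m\le3$ let $\sigma=m\,e_{12}+3e_{34}$ and $R=I+\sigma\otimes\sigma-m\,*$. This is an algebraic curvature operator with $K(\Pi)=1+\langle\sigma,\Pi\rangle^2\in[1,10]$. It has $V_\pm=2\mp2m$, $\rho=2m$ and $\Ric(e_1,e_1)=3+m^2$.
\end{ex}

\section{Harmonic Forms}\label{sectharm}

We now convert harmonic forms into test functions for two scalar operators. Taking the square root of the length of a harmonic form is a standard way to use Theorem~\ref{kato} (cf.\ \cite{Se2}, \cite{DR}).

\begin{prop}\label{twofunctions}
Let $M$ be a closed oriented four-manifold with $1<K\le10$, and suppose that $b^+>0$ and $b^->0$. Then there are a continuous function $\rho$ and smooth functions $u_+,u_-$ on $M$ such that
\begin{equation}\label{rhobounds}
|\rho|\le6,\qquad \Ric\ge3+\rho^2/4,
\end{equation}
and, for both choices of sign,
\begin{equation}\label{negative}
\int_M|\nabla u_\pm|^2+(2\mp\rho)u_\pm^2<0 .
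\end{equation}
\end{prop}

\Pf
By compactness $K\ge1+\epsilon$ for some $\epsilon>0$. Let $\rho$ be the imbalance of $R-\epsilon I$. Lemma~\ref{ricci} applies to this operator. It gives (\ref{rhobounds}), and it shows that the functions $V_\pm$ of $R$ itself satisfy
\begin{equation}\label{slack}
V_\pm\ge2\mp\rho+2\epsilon .
\end{equation}

Let $\omega\not\equiv0$ be a harmonic self-dual form. For $\lambda>0$ put $F=|\omega|^2+\lambda$ and $u=F^{1/4}$. Theorem~\ref{kato} gives $|\nabla F|^2\le\frac83F|\nabla\omega|^2$, which also holds at the zeros of $\omega$. By (\ref{bochner}) we have $\Delta F\ge2|\nabla\omega|^2+4V_+|\omega|^2$. Therefore
\[
\Delta u=\tfrac14F^{-3/4}\Delta F-\tfrac3{16}F^{-7/4}|\nabla F|^2\ \ge\ V_+|\omega|^2F^{-3/4}=V_+u-\lambda V_+F^{-3/4}.
\]
Multiply by $u$ and integrate by parts. Since $\lambda F^{-1/2}\le\sqrt\lambda$ and $u^2\ge|\omega|$, it follows from (\ref{slack}) that
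\[
\int_M|\nabla u|^2+(2-\rho)u^2\ \le\ \sqrt\lambda\int_M|V_+|-2\epsilon\int_M|\omega| .
\]
The right side is negative for small $\lambda$, and this gives $u_+$. An anti-self-dual harmonic form gives $u_-$ in the same way.
\done

\section{Needles}\label{sectneedle}

In this section we pass from the manifold to a single geodesic. Reducing two integral inequalities to one weighted segment is the localization method of Lov\'asz--Simonovits \cite{LS}, which has its origin in work of Payne--Weinberger \cite{PW}. The Riemannian version is due to Klartag.

\begin{defn}\label{defneedle}
A {\em needle} in a Riemannian $n$-manifold is a unit speed minimizing geodesic $c:J\to M$, defined on an open interval, together with a smooth integrable function $h:J\to(0,\infty)$ such that
\begin{equation}\label{needleineq}
(\log h)''+\frac{\big((\log h)'\big)^2}{n-1}\le-\Ric(c',c').
\end{equation}
The integral of a function $F$ over the needle is $\int_JF(c(t))\,h(t)\,dt$.
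\end{defn}

\begin{theo}[Klartag \cite{Kl}]\label{klartag}
Let $M$ be a closed Riemannian manifold of dimension $n\ge2$ and let $f$ be a continuous function with $\int_Mf=0$. Then there are a measurable set $Z\subset M$ and a family of needles $(c_q,h_q)$, indexed by a measure space $(Q,\nu)$, such that:
\begin{itemize}
\item[(i)] for every continuous function $F$,
\[
\int_MF=\int_ZF+\int_Q\Big(\int F(c_q(t))\,h_q(t)\,dt\Big)\,d\nu(q);
\]
\item[(ii)] $f$ vanishes almost everywhere on $Z$, and its integral over $\nu$-almost every needle is zero.
\end{itemize}
\end{theo}

\begin{remark}
The needles are the transport rays of a $1$-Lipschitz function, $h$ is a Jacobian determinant along the ray, and (\ref{needleineq}) is the traced Riccati inequality; see Section~3 of \cite{Kl}. The theorem is often quoted with a constant lower bound in place of $\Ric(c',c')$. That version implies the pointwise one. Indeed, one may apply it to the same Lipschitz function on each ball of a countable base of convex balls, and by uniqueness of disintegration the densities change only by constant factors.
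\end{remark}

\begin{prop}\label{oneneedle}
Under the hypotheses of Proposition~\ref{twofunctions} there is a compact interval $[a,b]$ carrying a continuous function $\rho$, a smooth positive function $h$ and smooth functions $u_\pm$ with the following properties. The functions $\rho$ and $y=h'/(3h)$ satisfy
\begin{equation}\label{riccati}
|\rho|\le6,\qquad y'\le-1-y^2-\frac{\rho^2}{12},
\end{equation}
and both of the integrals
\begin{equation}\label{forms}
Q_\pm(u_\pm)=\int_a^b\big((u_\pm')^2+(2\mp\rho)u_\pm^2\big)\,h\,dt
\end{equation}
are negative.
\end{prop}

\Pf
Let $F_\pm$ be the integrands in (\ref{negative}). After multiplying $u_-$ by a positive constant we have $\int_MF_+=\int_MF_-<0$. Apply Theorem~\ref{klartag} to $f=F_+-F_-$.

At a point where $F_+<0$ we have $\rho>2$, and at a point where $F_-<0$ we have $\rho<-2$. So $F_+\ge0$ wherever $F_+=F_-$, and hence $\int_ZF_+\ge0$. By (i), the integral of $F_+$ is negative over a set of needles of positive measure. By (ii), there is a needle over which $F_+$ and $F_-$ both have negative integral.

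By dominated convergence both integrals remain negative over a sufficiently large compact subinterval $[a,b]$. Now restrict $\rho$ and $u_\pm$ to the needle. Since $|u_\pm'|\le|\nabla u_\pm|$, the integrals (\ref{forms}) are negative. Finally (\ref{riccati}) follows from (\ref{needleineq}) with $n=4$ and from (\ref{rhobounds}).
\done

\section{A Comparison Theorem on Needles}\label{sectcomp}

Here we prove that the interval of Proposition~\ref{oneneedle} cannot exist.

\begin{theo}\label{comparison}
Let $h$ be smooth and positive on $[a,b]$, let $\rho$ be continuous, and suppose that $\rho$ and $y=h'/(3h)$ satisfy (\ref{riccati}). Then at least one of the quadratic forms $Q_+$ and $Q_-$ in (\ref{forms}) is nonnegative on $C^1([a,b])$.
\end{theo}

We will cut the interval where $h$ is largest, and on each half we will solve a Riccati inequality for $Q_+$ and one for $Q_-$. The solutions are built from one auxiliary function. Put
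\begin{equation}
H(x)=\frac92-\frac x4-\frac{x^2}9,
\end{equation}
and let $x_*$ be its positive root. Note that $x_*<27/5$. For $0\le x<x_*$ define
\begin{equation}
g(x)=\frac{x}{H(x)},\qquad D(x)=2x(3+2g)\,g_x-2g-g^2 ,
\end{equation}
where $g_x=dg/dx$. Then $g\ge0$, $g(0)=0$, and $g\to\infty$ as $x\to x_*$.

\begin{lemma}\label{elementary}
Let $w,y,\rho$ be real numbers with $|\rho|\le6$ and $x=w^2<x_*$. Then
\begin{equation}
E=2-x+g+\frac{\rho^2}{12}\,g-2\rho\,y\,w\,g_x+D\,y^2\ \ge\ 0 .
\end{equation}
\end{lemma}

\Pf
If $x=0$ then $E=2$, so assume $x>0$. A direct computation gives
\[
g_x=\frac{G}{H^2},\qquad D=\frac{xP}{H^3},\qquad 2-x+4g=\frac NH,\qquad 2-x+g=\frac{N-3x}{H},
\]
where
\begin{align*}
G&=H-xH_x=\frac92+\frac{x^2}9,\\
P&=6GH+4xG-2H^2-xH=81+\frac{45}4x+\frac{17}8x^2+\frac5{18}x^3-\frac8{81}x^4,\\
N&=(2-x)H+4x=9-x+\frac{x^2}{36}+\frac{x^3}9 .
\end{align*}
We claim that on $(0,x_*)$
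\begin{equation}\label{twopoly}
N-3x>0\qquad\text{and}\qquad NP-36G^2>0 .
\end{equation}

For the first inequality write $N-3x=(9-4x+x^3/9)+x^2/36$. The term in parentheses is nonnegative on $[0,3]$, and its minimum over $x\ge0$ is $9-16/\sqrt3>-1/4$. For $x\ge3$ we have $x^2/36\ge1/4$, so the sum is positive.

For the second we expand:
\[
\frac{NP-36G^2}{x}=\frac{81}4-\frac{207}8x+\frac{155}{16}x^2-\frac{29}{96}x^3
+x^4\Big(\frac{37}{108}+\frac{41}{1458}x-\frac8{729}x^2\Big).
\]
The last parenthesis is concave and exceeds $1/6$ at $x=0$ and at $x=27/5$, so it exceeds $1/6$ in between. Moreover
\[
-\frac{29}{96}x^3+\frac16x^4\ \ge\ \frac{x^2}{6}(x^2-2x)\ \ge\ -\frac{x^2}6 .
\]
Hence the whole expression is at least $20-26x+9x^2$, which has negative discriminant. This proves (\ref{twopoly}).

It follows from (\ref{twopoly}) that $N>0$, then that $P>0$, and so $D>0$. Minimizing $E$ over $y$ we find
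\[
E\ \ge\ 2-x+g+\rho^2\Big(\frac g{12}-\frac{x\,g_x^2}{D}\Big).
\]
The right side is an affine function of $\rho^2\in[0,36]$. At $\rho^2=0$ it equals $(N-3x)/H$, and at $\rho^2=36$ it equals $(NP-36G^2)/(HP)$. Both values are positive.
\done

\begin{lemma}\label{half}
Suppose that (\ref{riccati}) holds on $[a,t_0]$ and that $y>0$ on $[a,t_0)$. Then there is a real number $\ell$ such that, for all $u\in C^1([a,t_0])$ and both choices of sign,
\begin{equation}\label{halfineq}
\int_a^{t_0}\big((u')^2+(2\mp\rho)u^2\big)\,h\,dt\ \ge\ \mp\,\ell\,h(t_0)\,u(t_0)^2 .
\end{equation}
\end{lemma}

\Pf
If $t_0=a$ take $\ell=0$. Otherwise let $w$ be the solution of
\begin{equation}\label{ode}
w'=\rho-\big(3+2g(w^2)\big)\,y\,w,\qquad w(a)=0 .
\end{equation}
On a compact subinterval of $[a,t_0)$ the function $y$ has a positive lower bound. Since $g\to\infty$ at $x_*$, on such an interval $ww'<0$ whenever $w^2$ is close enough to $x_*$. So the solution exists on all of $[a,t_0)$, and $x=w^2$ stays below $x_*$.

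Set $s=y\,g(x)\ge0$. Using $g\ge0$, (\ref{riccati}) and (\ref{ode}), we compute
\[
s'=y'g+2y\,g_x\,ww'\ \le\ -\Big(1+y^2+\frac{\rho^2}{12}\Big)g+2\rho\,y\,w\,g_x-2x(3+2g)\,g_x\,y^2 .
\]
Adding $3ys+s^2+w^2=(3g+g^2)y^2+x$ and applying Lemma~\ref{elementary}, we get
\[
s'+3ys+s^2+w^2\le2-E\le2 .
\]
On the other hand (\ref{ode}) says that $w'+3yw+2sw=\rho$. Thus the functions $L_\pm=s\mp w$ vanish at $a$ and satisfy
\begin{equation}
L_\pm'+3yL_\pm+L_\pm^2\le2\mp\rho .
\end{equation}
Since $h'=3yh$, this gives
\[
(hL_\pm u^2)'\le h\big((2\mp\rho)u^2-L_\pm^2u^2+2L_\pm uu'\big)\le h\big((2\mp\rho)u^2+(u')^2\big).
\]
Integrate from $a$ to $t_1<t_0$ and use $L_\pm\ge\mp w$. We obtain (\ref{halfineq}) with $t_1$ in place of $t_0$ and $w(t_1)$ in place of $\ell$. Since $w$ is bounded, we may let $t_1\to t_0$ along a sequence on which $w(t_1)$ converges, and take $\ell$ to be the limit.
\done

\noindent{\bf Proof of Theorem~\ref{comparison}:}
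Let $t_0\in[a,b]$ be a point where $h$ is largest. By (\ref{riccati}) the function $y$ is strictly decreasing, so $y>0$ on $[a,t_0)$ and $y<0$ on $(t_0,b]$. Lemma~\ref{half} gives a number $\ell_1$ for the left half. Reversing the parameter changes the sign of $y$ and preserves (\ref{riccati}), so the lemma also gives a number $\ell_2$ for the right half. Adding, we have for every $u$
\[
Q_\pm(u)\ \ge\ \mp(\ell_1+\ell_2)\,h(t_0)\,u(t_0)^2 .
\]
If $\ell_1+\ell_2\le0$ then $Q_+$ is nonnegative, and otherwise $Q_-$ is.
\done

Proposition~\ref{oneneedle} and Theorem~\ref{comparison} together prove the first half of our main result.

\begin{theo}\label{definite}
A closed oriented four-manifold with $1<K\le10$ has $b^+=0$ or $b^-=0$.
\end{theo}

\section{The Signature and the Euler Characteristic}\label{sectsig}

In this section we compare the two integrands in (\ref{chern}) point by point, following the strategy of Ville \cite{Vi} and of \cite{BKM}. By (\ref{chern}),
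\begin{equation}\label{Phi}
24\pi^2(\chi-2\tau)=\int_M\Phi(R),\qquad\text{where}\quad\Phi(R)=7|C|^2-|A|^2-6|B|^2 .
\end{equation}

\begin{prop}\label{pointwise}
If an algebraic curvature operator has $1\le K\le10$, then $\Phi(R)\ge4/3$.
\end{prop}

\Pf
We use the notation of (\ref{Sblocks}), and we write $\hat A_0$ and $\hat C_0$ for the traceless parts of $\hat A$ and $\hat C$. By (\ref{traces}),
\[
\Phi(R)=\tfrac12(6+\alpha+\gamma)^2+7|\hat C_0|^2-|\hat A_0|^2-6|B|^2 .
\]
Let $\xi_1,\xi_2,\xi_3$ be orthonormal eigenvectors of $\hat A$ for $a_1,a_2,a_3$. Since $S\ge0$, we have $B^T\xi_i=0$ whenever $a_i=0$. Put $v_i=B^T\xi_i/\sqrt{a_i}$ if $a_i>0$, put $v_i=0$ otherwise, and let $m_i=|v_i|^2$. Then
\begin{equation}\label{schur}
|B|^2=\sum_i a_im_i,\qquad \hat C\ \ge\ \sum_iv_i\otimes v_i .
\end{equation}
The second statement says that the Schur complement of $\hat A$ in $S$ is nonnegative. It implies $\gamma\ge m_i$. Now choose a unit vector $\eta\in\Lambda^-$ with $v_i=\sqrt{m_i}\,\eta$, and apply the bound $K\le10$ to the plane $(\xi_i+\eta)/\sqrt2$. We get
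\begin{equation}\label{upper}
18\ \ge\ a_i+2\sqrt{a_im_i}+\langle\hat C\eta,\eta\rangle\ \ge\ (\sqrt{a_i}+\sqrt{m_i})^2 .
\end{equation}

From now on $\hat C$ and the $m_i$ are fixed. For $z\in[0,\infty)^3$ put $\zeta=z_1+z_2+z_3$ and
\[
\phi(z)=\tfrac12(6+\zeta+\gamma)^2+7|\hat C_0|^2-\sum_i\Big(z_i-\frac\zeta3\Big)^2-6\sum_iz_im_i ,
\]
so that $\Phi(R)=\phi(a_1,a_2,a_3)$.
\medskip

{\em We first claim that $\phi\ge18$ on the cube $[0,6]^3$.} Let $v$ be the $3\times3$ matrix with columns $v_i$. There is an orthogonal matrix $U$ with $v^Tv=U^T(vv^T)U$. By (\ref{schur}), $m_i$ is then at most the $i$-th diagonal entry of $U^T\hat CU$. Define $p,q\ge0$ by
\[
\tfrac23p^2=\sum_i\Big(z_i-\frac\zeta3\Big)^2,\qquad \tfrac23q^2=|\hat C_0|^2 .
\]
Splitting off the traces and using the Cauchy--Schwarz inequality, we find $\sum z_im_i\le\frac13\zeta\gamma+\frac23pq$. Therefore
\begin{equation}\label{cube}
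\phi(z)\ \ge\ 18+6(\zeta+\gamma)+\tfrac12(\zeta-\gamma)^2+\tfrac23(7q+p)(q-p).
\end{equation}
If $q\ge p$ the claim follows, so suppose $r=p-q>0$. We have
\[
p^2=\sum_iz_i^2-\sum_{i<j}z_iz_j\le\max_iz_i^2,
\]
so $p\le6$ and $p\le\zeta$. In the same way $q\le\gamma$. Since $r\le6$ and $\frac12(\zeta-\gamma)^2\ge r(\zeta-\gamma)-\frac12r^2$,
\[
6(\zeta+\gamma)+\tfrac12(\zeta-\gamma)^2\ \ge\ (6+r)p+(6-r)q-\tfrac12r^2=6(2q+r)+\tfrac12r^2 .
\]
We insert this in (\ref{cube}) and use $6\ge p=q+r$:
\[
\phi(z)-18\ \ge\ (q+r)(2q+r)+\tfrac12r^2-\tfrac23r(8q+r)=2q^2-\tfrac73qr+\tfrac56r^2 .
\]
The last quadratic form is positive definite, which proves the claim.
\medskip

{\em Next we move from the cube to $(a_1,a_2,a_3)$.} Start at $z_i=\min\{a_i,6\}$, and raise the coordinates with $a_i>6$ to their values $a_i$ one at a time. Since $\gamma\ge m_i$,
\[
\frac{\partial\phi}{\partial z_i}=6-\frac{z_i}3+\frac53\sum_{j\ne i}z_j+\gamma-6m_i\ \ge\ 6-\frac{z_i}3-5m_i+\frac53\sum_{j\ne i}z_j .
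\]
Write $a_i=6+d$. By (\ref{upper}) we have $0<d\le12$ and $m_i\le(\sqrt{18}-\sqrt{6+d})^2$. Integrating, we see that raising $z_i$ lowers $\phi$ by at most
\begin{equation}\label{loss}
d\Big(k(d)-\frac53\sum_{j\ne i}z_j\Big),\qquad\text{where}\quad k(d)=5\big(\sqrt{18}-\sqrt{6+d}\,\big)^2+\frac d6-4 .
\end{equation}
The function $k$ is convex, and
\[
k(0)=116-60\sqrt3<13,\qquad k(2)=\tfrac{19}3<7,\qquad k(6)=147-60\sqrt6<1,\qquad k(12)=-2 .
\]
Hence $k\le13-3d$ on $[0,2]$, $k\le10-\frac32d$ on $[2,6]$, and $k\le1$ on $[6,12]$. It follows that on all of $[0,12]$
\[
d\,k(d)\le\tfrac{50}3\qquad\text{and}\qquad d\,\big(k(d)-10\big)\le\tfrac34 .
\]
If only one coordinate is raised, then $\phi$ drops by at most $50/3$. If two or three are raised, then $\sum_{j\ne i}z_j\ge6$ at every step, so by (\ref{loss}) each step costs at most $3/4$. In all cases $\Phi(R)\ge18-50/3=4/3$.
\done

\begin{theo}\label{signature}
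Let $M$ be a closed oriented four-manifold. Suppose that at each point there is a number $\kappa\neq0$ such that $1\le K/\kappa\le10$ for all two-planes at that point. Then $\chi>2|\tau|$.
\end{theo}

\Pf
Since $\Phi$ is a quadratic form in $R$, Proposition~\ref{pointwise} gives $\Phi(R)=\kappa^2\Phi(R/\kappa)>0$ at every point. So $\chi>2\tau$ by (\ref{Phi}). Reversing the orientation gives $\chi>-2\tau$.
\done

The next example shows that there is little room left in Proposition~\ref{pointwise}.

\begin{ex}\label{eleven}
In (\ref{Sblocks}) take $\theta=\lambda>0$, $\hat A={\rm diag}(8\lambda,0,0)$, $B={\rm diag}(4\lambda,0,0)$ and $\hat C={\rm diag}(2\lambda,0,0)$. Then $1\le K\le1+9\lambda$ and $\Phi(R)=18+60\lambda-70\lambda^2$. For $\lambda=10/9$ we have $1\le K\le11$ and $\Phi(R)=-142/81<0$.
\end{ex}

\section{Applications to Pinched Four-Manifolds}\label{sectappl}

We can now put the two halves together.

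\begin{theo}\label{main}
Let $M$ be a closed orientable Riemannian four-manifold with $1/10<K\le1$. Then $M$ is homeomorphic to $S^4$ or to $\CP^2$.
\end{theo}

\Pf
Orient $M$ and rescale the metric so that $1<K\le10$. By Synge's theorem $M$ is simply connected, so $\chi=2+b_2$. By Theorem~\ref{definite} we have $|\tau|=b_2$. Theorem~\ref{signature} then reads $2+b_2>2b_2$, so $b_2\le1$. The intersection form is therefore zero or $(\pm1)$. By Freedman's theorem \cite{Fr}, a smooth closed simply connected four-manifold is determined up to homeomorphism by its intersection form.
\done

\begin{coro}
Every metric on $S^2\times S^2$, on $\CP^2\#\CP^2$ or on $\CP^2\#\overline{\CP}{}^2$ satisfies $\min K\le\frac1{10}\max K$.
\end{coro}

\Pf
These manifolds are closed and simply connected, so $\max K>0$ by the Cartan--Hadamard theorem. They have $b_2=2$, so the claim follows from Theorem~\ref{main}.
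\done

\begin{coro}
A closed nonorientable four-manifold with $1/10<K\le1$ has fundamental group $\mathbf Z_2$, and its universal cover is homeomorphic to $S^4$.
\end{coro}

\Pf
The orientation cover has an orientation reversing isometry, so its signature is zero. By Theorem~\ref{main} it is homeomorphic to $S^4$.
\done

We end with two questions which our arguments leave unanswered.

\begin{problem}\label{optimal}
What is the infimum of the constants $\delta$ for which every closed orientable $\delta$-pinched four-manifold is homeomorphic to $S^4$ or $\CP^2$? By Example~\ref{eleven}, reaching $1/11$ will take more than a pointwise comparison of the two integrands in (\ref{chern}). One might look for a version of Theorem~\ref{comparison} which applies to two self-dual forms.
\end{problem}

\begin{problem}\label{pointwiseprob}
Does Theorem~\ref{main} hold under pointwise pinching? Theorem~\ref{signature} does, but the proof of Theorem~\ref{definite} uses the same curvature bounds along the whole needle.
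\end{problem}

\end{document}
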